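# Deterministic volume approximation for the fractional independence and matching polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic fully polynomial-time approximation scheme (FPTAS) for the volumes of the fractional independence polytope and the fractional matching polytope of any bounded-degree graph. Earlier schemes applied only after truncating these polytopes to a slight enlargement of an inscribed cube. Removing the truncation answers questions of Bencs and Regts and of Guo and N. We also count the integer points of every dilate of the matching polytope, and prove a zero-free strip for its Laplace transform whose width does not depend on the degree. The method adapts the diagonal-dominance argument that Moallemi and Van Roy used to analyse min-sum message passing.

## 1. Introduction

For a graph $G=(V,E)$ and vectors $c,b\in\mathbb R^V$, let
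$$
\mathrm{IND}(G,c)=\{x\in\mathbb R^V:\ 0\le x_v\le c_v,\ \ x_u+x_v\le1\ \text{ for } uv\in E\},
$$
$$
\mathrm{MAT}(G,b)=\Big\{x\in\mathbb R_{\ge0}^E:\ \sum_{e\ni v}x_e\le b_v\ \text{ for } v\in V\Big\}.
$$
The fractional independence and matching polytopes are the cases $c\equiv1$ and $b\equiv1$. We write $|x|$ for the coordinate sum of a nonnegative vector.

### Previous results

The volume of a convex body can be approximated in randomized polynomial time [DFK], but not in deterministic polynomial time from a membership oracle [BF]. For explicitly given polytopes the deterministic question is open, and the two families above have served as test cases. For maximum degree $\Delta$, the best results were as follows.

- Gamarnik and Smedira [GS] gave a quasi-polynomial scheme for $\mathrm{IND}(G,c)$ with $c\equiv\frac12+O(\Delta^{-2})$.
- Bencs and Regts [BR] gave an FPTAS for $c\equiv\frac12+O(\Delta^{-1})$. They posed larger $c$, and ideally $c\equiv1$, as an open problem.
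- Guo and N [GN] gave an FPTAS for $\mathrm{MAT}(G,1)\cap[0,(1+O(\Delta^{-1}))/\Delta]^E$. They asked whether truncation can be avoided, and described this as apparently out of reach of current deterministic methods.

The cubes $[0,\frac12]^V$ and $[0,1/\Delta]^E$ lie inside the respective polytopes, so these results are perturbative. Other recent deterministic algorithms give exponential approximation factors [LM], or treat different bodies [Ba26, Gu].

For integer points, an FPTAS is known for matchings [BGKNT] and for $0/1$-valued $b$-matchings [HLQZ] on bounded-degree graphs. The general algorithm of [CFGZZ] has an exponent that grows with the alphabet size, so applying it to a fine discretization does not give polynomial time.

### New results

**Theorem 1.** Fix $\Delta\ge2$. Given a graph $G$ of maximum degree at most $\Delta$ and $\varepsilon\in(0,1)$, each of the following can be approximated within a factor $e^{\pm\varepsilon}$, deterministically and in time polynomial in the input length and $1/\varepsilon$:

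- (a) $\operatorname{vol}\mathrm{IND}(G,c)$, for rational $c\in[1/\Delta,1]^V$;
- (b) $\operatorname{vol}\mathrm{MAT}(G,b)$, for rational $b\in[1/\Delta,1]^V$;
- (c) the number of integer points of $\mathrm{MAT}(G,b)$, for positive integers $b_v$ given in binary with $\max b_v\le\Delta\min b_v$.

For bipartite $G$, the number $|V|!\operatorname{vol}\mathrm{IND}(G,1)$ counts the linear extensions of the associated height-two poset [St]. So (a) also gives an FPTAS for linear extensions of bounded-degree posets of height two.

Theorem 1 rests on two zero-free regions. The first needs no degree bound.

**Theorem 2.** Let $G$ be any loopless multigraph, and suppose $\Re\lambda>-1/50$ and $|\Im\lambda|<1/100$. Then
$$
\int_{\mathrm{MAT}(G,b)}e^{-\lambda|x|}\,dx\ne0\qquad\text{for all } b\in(0,1]^V,
$$
$$
\sum_{x\in\mathrm{MAT}(G,b)\cap\mathbb Z^E}e^{-\lambda|x|/N}\ne0\qquad\text{for all } N\ge1,\ b\in\{0,\dots,N\}^V .
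$$

**Theorem 3.** For all $\Delta$ and $\Lambda>0$ there is $\delta>0$ with the following property. If $G$ has maximum degree at most $\Delta$ and $c\in(0,1]^V$, then $\int_{\mathrm{IND}(G,c)}e^{-\lambda|x|}dx\neq0$ for all complex $\lambda$ within distance $\delta$ of $[0,\Lambda]$.

We also show that the continuous hard-core model has at most one Gibbs measure on every bounded-degree graph, at every activity (Corollary 6). Gamarnik and Ramanan [GR] proved uniqueness on regular trees.

The exponent in Theorem 1 depends on $\Delta$ and is very large. Guo and N also ask about hypergraph matching polytopes. Our results cover hypergraphs in which all edges have size at most two or all vertices have degree at most two. The general hypergraph case remains open.

### Method

Moallemi and Van Roy [MVR] unroll a local iteration into a computation tree and study its response to a *linear perturbation*. Diagonal dominance makes that response a contraction in a sup norm, however many leaves the tree has. We transfer this idea from optimization to integration, with the linear perturbation $\lambda|x|$.

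Their hypothesis concerns the Hessian of a smooth objective, and a polytope has no such Hessian. The work lies in finding recursions that are diagonally dominant.

For matchings (Section 2), we construct an exact computation tree with scalar messages by repeatedly *duplicating* edges. Its dominance margin is the expected slack of a constraint. This yields a maximum principle for the phases created by a complex perturbation.

For independent sets (Section 3), we unroll the heat-bath iteration in quantile coordinates. Each update has a Jacobian row whose absolute sum is less than one.

Section 4 turns zero-freeness into an algorithm, using a variant of Barvinok's interpolation method [Ba16].

## 2. The matching polytope

Fix $N\ge1$, put $\phi=1/(100N)$, and fix $y\in\mathbb C$ with
$$
|\arg y|\le\phi/2,\qquad |y|\ge e^{-\phi}\ (\ge 0.99).
$$
For a loopless multigraph $G$ and $b\in\{0,\dots,N\}^V$, define
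$$
W_G(b)=\sum_{x\in\mathrm{MAT}(G,b)\cap\mathbb Z^E}y^{|b|-2|x|}.
$$
The exponent is the total slack, where the slack at $v$ is $b_v-\sum_{e\ni v}x_e$. We write $b-u$ for $b$ with its $u$-coordinate decreased by one.

**Proposition 4.** For all such $G$ and $b$ we have $W_G(b)\ne0$. If $b_u\ge1$, the ratio $R_u(G,b)=W_G(b)/W_G(b-u)$ satisfies
$$
|R_u(G,b)|\ge|y|,\qquad|\arg R_u(G,b)|\le\phi .
$$

*Proof.* We use induction on $|b|$, for all multigraphs simultaneously. Clearly $W_G(0)=1$. Let $b_u\ge1$, and write $W=W_G$ and $R=R_u(G,b)$.

**Step 1: condition on the edges at $u$.** Let $\xi$ range over the nonnegative integer assignments to the edges at $u$ that respect the capacities $b$. Let $b^\xi$ be the vector of remaining capacities, with its $u$-coordinate set to zero. Put
$$
\omega(\xi)=y^{-|\xi|}\,W(b^\xi)/W(b^0).
$$
Increasing a coordinate of $\xi$ by one divides $\omega$ by $yR'$, where $R'$ is a ratio covered by the induction hypothesis. This has two consequences:

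- (i) $|\arg\omega(\xi)|\le\frac32\phi N=0.015$.
- (ii) Decreasing one coordinate of $\xi$ by any amount multiplies $|\omega|$ by at least $e^{-2\phi N}\ge\frac12$.

Let $\Sigma_<$ and $\Sigma_=$ be the sums of $\omega(\xi)$ over $|\xi|<b_u$ and over $|\xi|=b_u$. Then
$$
W(b)=y^{b_u}W(b^0)(\Sigma_<+\Sigma_=),\qquad W(b-u)=y^{b_u-1}W(b^0)\Sigma_< .
$$
By (i), $\Sigma_<\ne0$ and $\Re(\Sigma_=/\Sigma_<)\ge0$. Since $R=y(1+\Sigma_=/\Sigma_<)$, we get $|R|\ge|y|$ and $W(b)\neq0$. It remains to bound $\arg R$.

For $|\xi|<b_u$ put $s(\xi)=b_u-1-|\xi|$. Define the complex means
$$
m_e=\frac1{\Sigma_<}\sum_{|\xi|<b_u}\xi_e\,\omega(\xi),\qquad 
S=\frac1{\Sigma_<}\sum_{|\xi|<b_u}s(\xi)\,\omega(\xi).
$$
Here and below, $e$ ranges over edges at $u$. We claim that
$$
S+\sum_e m_e=b_u-1,\qquad \Re S\ge0,\qquad\sum_e|m_e|\le1.01N,\qquad|m_e|\le4\,\Re S. \tag{1}
$$
The identity is immediate. Let $\hat{\mathbb E}$ denote expectation over $\{|\xi|<b_u\}$ with probabilities proportional to $|\omega|$. By (i),
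$$
|m_e|\le\frac{\hat{\mathbb E}\xi_e}{\cos 0.015}\le1.01\,\hat{\mathbb E}\xi_e,\qquad 
\Re S\ge\cos(0.03)\,\hat{\mathbb E}s\ge0.99\,\hat{\mathbb E}s .
$$
On the event $\xi_e>s$, exchange the values of $\xi_e$ and $s$. This map is injective and preserves feasibility. By (ii), it reduces the weight by a factor of at most two. Splitting according to whether $\xi_e\le s$ therefore gives $\hat{\mathbb E}\xi_e\le\hat{\mathbb E}s+2\hat{\mathbb E}s$. This proves (1).

**Step 2: the computation tree.** An edge $e=uv$ with $b_v=0$ always carries the value zero and has $m_e=0$. We omit such edges from all sums.

If $b_u=1$, we have the recursion of Heilmann and Lieb [HL],
$$
R=y+\sum_{e=uv}\frac1{R_v(G,b-u)} .
$$
Every term lies in the convex cone $|\arg z|\le\phi$, so $R$ does too. From now on assume $b_u\ge2$.

For $e=uv$, let $G_e$ be $G$ with an extra parallel copy $e'$ of $e$, and write $W_e=W_{G_e}$. There are exactly $x_e$ ways to write $x_e-1$ as an ordered sum of two nonnegative integers. So weighting configurations by $x_e$ is the same as passing to $G_e$ and lowering the capacities of $u$ and $v$ by one. This correspondence preserves every slack. Applied at capacities $b-u$, it gives
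$$
m_e=W_e(b-2u-v)/W(b-u).
$$
Next, $W(b)-yW(b-u)$ is the weight of the configurations with zero slack at $u$. These satisfy $b_u=\sum_e x_e$, so the same correspondence gives
$$
b_u\big(W(b)-yW(b-u)\big)=\sum_{e=uv}\big(W_e(b-u-v)-yW_e(b-2u-v)\big).
$$
Finally, splitting according to whether $x_{e'}=0$ gives
$$
W_e(b-u)=W(b-u)+W_e(b-2u-v).
$$
Set $A_e=R_u(G_e,b-u-v)$ and $B_e=R_v(G_e,b-u)$. Both are covered by the induction hypothesis. The last three identities become
$$
R=y+\frac1{b_u}\sum_e m_e(A_e-y),\qquad m_e=\frac1{A_eB_e-1}. \tag{2}
$$

This recursion is diagonally dominant. For real $y\ge1$, differentiating (2) and using (1) gives
$$
\sum_e\left(\Big|\frac{\partial\log R}{\partial\log A_e}\Big|+\Big|\frac{\partial\log R}{\partial\log B_e}\Big|\right)=1-\frac{y(1+S)}{b_uR}<1 .
$$
The next step proves the complex form of this inequality that we need.

**Step 3: the maximum principle.** Put
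$$
\alpha_e=e^{-\mathrm i\phi}A_e,\qquad\beta_e=e^{\mathrm i\phi}B_e,\qquad e^{-\mathrm i\phi}y=\eta-\mathrm i\tau\quad(\eta,\tau\in\mathbb R).
$$
Then $\arg\alpha_e\in[-2\phi,0]$, $\arg\beta_e\in[0,2\phi]$ and $|\alpha_e|,|\beta_e|\ge|y|$. Also
$$
|y|\cos2\phi\le\eta\le|y|,\qquad\tau\ge|y|\sin(\phi/2)\ge\phi/3 .
$$
Multiply (2) by $b_ue^{-\mathrm i\phi}$, take imaginary parts, and use the identity in (1):
$$
b_u\,\Im(e^{-\mathrm i\phi}R)=-\tau(1+\Re S)+\sum_e\Im\big(m_e(\alpha_e-\eta)\big). \tag{3}
$$
Drop the subscript $e$. Since $m=1/(\alpha\beta-1)$, we have
$$
\Im\big(m(\alpha-\eta)\big)=|m|^2\Big[-\big(|\alpha|^2-\eta\,\Re\alpha\big)\Im\beta+\big(\eta\,\Re\beta-1\big)\Im\alpha\Big].
$$
The first term in brackets is nonpositive, because $|\alpha|\ge\eta$ and $\Im\beta\ge0$. For the second term, $-2\phi|\alpha|\le\Im\alpha\le0$ and
$$
\eta\,\Re\beta\ge|y|^2\cos^22\phi\ge(1-2\phi)(1-4\phi^2)\ge1-3\phi .
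$$
Hence the bracket is at most $6\phi^2|\alpha|$. By (1),
$$
|\alpha m|=|1+m|/|\beta|\le4(1+\Re S)/0.99 .
$$
The sum in (3) is therefore at most
$$
6\phi^2\cdot1.01N\cdot\frac{4(1+\Re S)}{0.99}\le25\phi^2N(1+\Re S)=\frac\phi4(1+\Re S).
$$
As $\tau\ge\phi/3$, we conclude that $\Im(e^{-\mathrm i\phi}R)\le0$. The complex-conjugate argument gives $\Im(e^{\mathrm i\phi}R)\ge0$. Together these say that $|\arg R|\le\phi$. ∎

**Proof of Theorem 2.** Take $y=e^{\lambda/(2N)}$, which satisfies the assumptions above. The sum in the theorem equals $y^{-|b|}W_G(b)$, so it is nonzero.

For real $b\in(0,1]^V$, apply this to the capacities $\lfloor Nb_v\rfloor$. After multiplication by $N^{-|E|}$, the sums converge to the integral as $N\to\infty$, locally uniformly in $\lambda$. The integral is positive at $\lambda=0$. By Hurwitz's theorem it has no zero in the open half-strip. ∎

## 3. The independence polytope

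In this section constants depend only on $\Delta$ and $\Lambda$. Fix a real $\lambda\in[0,\Lambda]$. Let $\mathbb E_{G,c}$ denote expectation under the probability density proportional to $e^{-\lambda|x|}$ on $\mathrm{IND}(G,c)$. We call $c_v$ the *cap* at $v$.

### 3.1 Contraction of the unrolled iteration

Given the other coordinates, $x_i$ has density proportional to $e^{-\lambda t}$ on $[0,r_i(x)]$, where
$$
r_i(x)=\min\big(c_i,\ 1-\max_{u\sim i}x_u\big)
$$
and an empty maximum is zero. Put $K(r)=\int_0^re^{-\lambda t}dt$ and $h(U,r)=K^{-1}(UK(r))$. The heat-bath update is $x_i\leftarrow h(U,r_i(x))$, with a fresh uniform $U\in[0,1]$. It is defined for all $x\in[0,1]^V$, and
$$
0\le\partial_rh(U,r)=\frac{Ue^{-\lambda r}}{1-U+Ue^{-\lambda r}}\le U. \tag{4}
$$

Properly colour the graph with $q=\Delta+1$ colours. A *round* updates all vertices of one colour, and the colours are used cyclically. Put $p=2\Delta$.

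**Lemma 5.** Run two copies $x,x'$ of this process with the same uniform variables. The quantity $D=\sup_i\mathbb E|x_i-x_i'|^p$ never increases, and it is at least halved by any $q$ consecutive rounds.

*Proof.* We have $|r_i(x)-r_i(x')|\le\max_{u\sim i}|x_u-x_u'|$. By (4), the value of $\mathbb E|x_i-x_i'|^p$ after an update of $i$ is at most
$$
\mathbb E[U^p]\sum_{u\sim i}\mathbb E|x_u-x_u'|^p\le\frac{\Delta}{p+1}D\le D/2 .
$$
Every vertex is updated in any $q$ consecutive rounds. ∎

**Corollary 6.** On any countable graph of bounded degree, the model with spins in $[0,1]$, constraints $x_u+x_v\le1$ and single-site weight $e^{-\lambda x}dx$ has at most one Gibbs measure, for every $\lambda\in\mathbb R$.

*Proof.* The equality in (4) holds for every real $\lambda$. It gives
$$
0\le\partial_rh\le \frac{Ue^{|\lambda|}}{1-U+Ue^{|\lambda|}}<1\quad\text{almost surely.}
$$
For large $p$, the $p$-th moment of this bound is at most $1/(2\Delta)$, so Lemma 5 holds with that $p$. Each round preserves every Gibbs measure. Starting the two copies from two Gibbs measures shows that their finite-dimensional marginals agree. ∎

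### 3.2 Sensitivity to one cap

We return to finite graphs and $\lambda\in[0,\Lambda]$. Put $\rho=2^{-1/(2pq)}$. For a bounded measurable $\Phi:[0,1)^V\to\mathbb C$, let $\operatorname{osc}_i\Phi$ be the supremum of $|\Phi(x)-\Phi(x')|$ over pairs that differ only at $i$. Define
$$
\|\Phi\|_v=\max_i\ \rho^{\operatorname{dist}_G(v,i)}\operatorname{osc}_i\Phi ,
$$
with $\rho^\infty=0$. It is essential that this is a maximum over $i$ rather than a sum.

**Lemma 7.** Let $w$ be a real function of $(x_u)_{u\sim v}$ that is $1$-Lipschitz in the sup norm. If $\Phi$ does not depend on $x_v$, then
$$
|\operatorname{Cov}_{G-v,c}(w,\Phi)|\le C_1\|\Phi\|_v .
$$

*Proof.* Work with the measure on $G-v$. Let $Q_t$ be the Markov operator of the $t$-th round. Set $w_0=w$ and $w_t=Q_tw_{t-1}$.

The function $w_t$ depends only on coordinates within distance $t+1$ of $v$. Lemma 5, with the colours taken in reverse order, shows that its sup-norm Lipschitz constant is at most $\Delta2^{-\lfloor t/q\rfloor/p}\le2\Delta\rho^{2t}$. Hence
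$$
\sum_i|\partial_iw_t|\le2\Delta\rho^{2t}\quad\text{almost everywhere.} \tag{5}
$$
Since $\mathbb Ew_t=\mathbb Ew$, it also follows that $w_t\to\mathbb Ew$ uniformly. Therefore
$$
\operatorname{Cov}(w,\Phi)=\sum_{t\ge0}\mathbb E\big[(w_t-Q_{t+1}w_t)\Phi\big].
$$

Let $P_i$ denote conditional expectation given all coordinates except $i$. Within a colour class these are commuting orthogonal projections, and their product is the operator of that round. Expand $I-Q_{t+1}=\sum_i(I-P_i)\prod_{j<i}P_j$ over the class. Since $|(I-P_i)\Phi|\le\operatorname{osc}_i\Phi$, we obtain
$$
\big|\mathbb E[(w_t-Q_{t+1}w_t)\Phi]\big|\le\sum_i\operatorname{osc}_i\Phi\cdot\mathbb E|w_t-P_iw_t| .
$$
The conditional density of $x_i$ is at least $e^{-\Lambda}$ on $[0,r_i]$, so
$$
|w_t-P_iw_t|\le\int_0^{r_i}|\partial_iw_t|\,dx_i\le e^{\Lambda}P_i|\partial_iw_t| .
$$
Every contributing $i$ has $\operatorname{osc}_i\Phi\le\rho^{-t-1}\|\Phi\|_v$. By (5), the $t$-th term is at most $2\Delta e^\Lambda\rho^{t-1}\|\Phi\|_v$. Summing over $t$ proves the lemma. ∎

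**Lemma 8.** There is $C\ge1$ such that, whenever $c,c'\in(0,1]^V$ differ only at $v$,
$$
|\mathbb E_{G,c}\Phi-\mathbb E_{G,c'}\Phi|\le C\|\Phi\|_v .
$$

*Proof.* Let $\Phi_0$ be $\Phi$ with $x_v$ set to zero. Then $|\Phi-\Phi_0|\le\|\Phi\|_v$. By the triangle inequality, it suffices to prove
$$
|\mathbb E_{G,c}\Phi_0-\mathbb E_{G-v,c}\Phi_0|=O(\|\Phi\|_v)\quad\text{for every } c. \tag{6}
$$

*Case $c_v\ge\frac12$.* Integrating out $x_v$ reweights the measure on $G-v$ by the $1$-Lipschitz function $w=K(r_v(x))$. The left side of (6) equals $|\operatorname{Cov}_{G-v,c}(w,\Phi_0)|/\mathbb E_{G-v,c}w$.

Each coordinate has a nonincreasing conditional density. It is therefore at most $\frac12$ with conditional probability at least $\frac12$, whatever the other coordinates are. Thus $\mathbb E_{G-v,c}w\ge2^{-\Delta}K(\frac12)$, and Lemma 7 gives (6). In particular, the lemma holds on every graph of maximum degree at most $\Delta$ when both $c_v,c'_v\ge\frac12$.

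*Case $c_v<\frac12$.* Condition on $x_v=t<\frac12$. The remaining coordinates follow the measure on $G-v$ in which each neighbour $u$ of $v$ has cap $\min(c_u,1-t)$. At most $\Delta$ caps change, and a cap that changes exceeds $\frac12$ both before and after.

Change these caps one at a time and apply the first case in $G-v$. Because $\operatorname{dist}_{G-v}(u,i)\ge\operatorname{dist}_G(v,i)-1$, each change costs $O(\rho^{-1}\|\Phi\|_v)$. Averaging over $t$ gives (6). ∎

### 3.3 Proof of Theorem 3

We condition on a ball of constant radius, as in [CFGZZ]. For Potts and Holant models, Shao and Shi [SS] have shown that coupling bounds on influences imply zero-freeness. The following is a self-contained argument of that kind for our continuous model.

With $C$ from Lemma 8, choose an integer $L\ge1$ such that $3C\Delta\rho^L\le\frac14$. Put
$$
M=(\Delta+1)^L,\qquad\gamma=\frac1{8\Delta M},\qquad\delta=\frac{\gamma}{12C}.
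$$
Fix $\zeta\in\mathbb C$ with $|\zeta|\le\delta$, and let $F(G,c)=\mathbb E_{G,c}e^{-\zeta|x|}$. This is the integral at $\lambda+\zeta$ divided by the integral at $\lambda$. So it suffices to prove the following claim.

> For all caps, $F(G,c)\ne0$. If $c,c'$ differ at no more than one vertex, then $F(G,c')/F(G,c)=e^z$ for some $z$ with $|z|\le\gamma$.

We use induction on $|V|$. The graph with no vertices has $F=1$.

Suppose $c,c'$ agree outside $v$. Let $B$ be the ball of radius $L$ about $v$, so $|B|\le M$. For $x\in[0,1)^B$, define positive caps on $G-B$ by
$$
c^x_u=\min\big(c_u,\ 1-\max_{i\in B,\,i\sim u}x_i\big),
$$
and set
$$
\Phi(x)=e^{-\zeta|x|}\,F(G-B,c^x)/F(G-B,c).
$$
This function is the same for $c$ and $c'$. Conditioning on the coordinates in $B$ gives
$$
F(G,c)=F(G-B,c)\,\mathbb E_{G,c}\Phi,\qquad F(G,c')=F(G-B,c)\,\mathbb E_{G,c'}\Phi .
$$

Changing $x_i$ changes at most $\Delta$ caps in $G-B$, and it changes none unless $\operatorname{dist}(v,i)=L$. By induction, it multiplies $\Phi$ by $e^z$ with
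$$
|z|\le\ell_i:=\delta+\Delta\gamma\,\mathbf 1\{\operatorname{dist}(v,i)=L\}.
$$
We have $\Phi(0)=1$ and $\sum_{i\in B}\ell_i\le\frac14$. Hence $|\Phi-1|\le e^{1/4}-1<\frac13$ everywhere, and $\operatorname{osc}_i\Phi\le2\ell_i$.

The first bound gives $|\mathbb E_{G,c}\Phi|\ge\frac23$, so $F(G,c)\ne0$. The second gives $\|\Phi\|_v\le2(\delta+\Delta\gamma\rho^L)$. By Lemma 8,
$$
\left|\frac{F(G,c')}{F(G,c)}-1\right|\le3C(\delta+\Delta\gamma\rho^L)\le\frac\gamma2 .
$$
Taking the principal logarithm completes the induction. ∎

## 4. The algorithm

After increasing $\Delta$ by one, every polytope in Theorem 1 has the form
$$
P=\{x\in\mathbb R^n_{\ge0}:Ax\le b\},\qquad b\in[1/\Delta,1]^m,
$$
where $A$ is a $0/1$ matrix with between $1$ and $\Delta$ ones in each row and column. In (a), the caps are included as rows. In (b) and (c), isolated vertices are discarded. In (c), the capacities are divided by $N=\max b_v$.

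Put $d=\Delta^2$, so that $[0,1/d]^n\subseteq P\subseteq[0,1]^n$. Define
$$
Z_N(\lambda)=N^{-n}\sum_{x\in NP\cap\mathbb Z^n}e^{-\lambda|x|/N},\qquad Z_\infty(\lambda)=\int_Pe^{-\lambda|x|}dx .
$$
We must approximate $Z_N(0)$, where $N=\infty$ in (a) and (b). We first evaluate $Z_N$ at large real $\lambda$, and then extrapolate.

### 4.1 Large real fields

The next lemma uses the standard polymer recursion, truncated in the manner of correlation-decay algorithms. We give the details because the alphabet may be exponentially large.

**Lemma 9.** There is an integer $\Lambda_0=\Lambda_0(\Delta)\ge 1$ with the following property. For rational $\lambda\in[\Lambda_0,\Lambda_0+2]$, and for $N$ given in binary or $N=\infty$, the value $\log Z_N(\lambda)$ can be computed to additive error $\varepsilon$ in time polynomial in the input length and $1/\varepsilon$.

*Proof.* **Reduction to finite $N$.** The union of the cubes $(x+[0,1)^n)/N$ over $x\in NP\cap\mathbb Z^n$ contains $P$ and is contained in $(1+d/N)P$. For $\lambda\ge0$, it follows that
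$$
0\le\log Z_N(\lambda)-\log Z_\infty(\lambda)\le n(\lambda+d)/N .
$$
So we may assume that $N$ is finite.

**A product measure.** Write $t\in\{0,\dots,N\}$ in binary with digits $t_\ell$. Choose positive rationals $g_\ell$ close enough to $e^{-\lambda2^\ell/N}$ that $g(t)=\prod_\ell g_\ell^{t_\ell}$ is within a factor $e^{\pm\varepsilon/(4n)}$ of $e^{-\lambda t/N}$.

Let $x_1,\dots,x_n$ be independent, each with law proportional to $g$ on $\{0,\dots,N\}$. Call row $j$ *violated* if $(Ax)_j>Nb_j$. For a set $J$ of rows, let $p_J$ be the probability that all of them are violated, and let $\Xi_J>0$ be the probability that none is. Up to a factor $e^{\pm\varepsilon/4}$,
$$
Z_N(\lambda)=N^{-n}\Big(\sum_tg(t)\Big)^n\,\Xi_{[m]} .
$$

Each $p_J$ can be computed exactly in time $2^{O(|J|)}$ times a polynomial. It involves at most $\Delta|J|$ variables. Process their binary digits together by dynamic programming, least significant first. For each row, store a carry of size at most $\Delta$ and the current comparison with $\lfloor Nb_j\rfloor$. For each variable, store the current comparison with $N$. There are $2^{O(|J|)}$ states, and the weights factor over digits. The same method computes $\sum_tg(t)$.

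Call two rows adjacent if they share a variable. Each row has fewer than $d$ neighbours, so $J$ contains at least $|J|/d$ pairwise nonadjacent rows. A violated row contains a variable exceeding $N/d$. Comparison with the values in $[0,N/(2d)]$ gives
$$
\Pr(x_i>N/d)\le8d\,e^{-\lambda/(2d)} .
$$
Thus, for any fixed $\theta>0$, a large enough $\Lambda_0$ ensures $p_J\le\theta^{|J|}$ for all $J$. Choose $\theta$ so that
$$
\sum_{k\ge1}(ed\theta)^k\,dk\,2^{dk+k+1}\le\tfrac12 . \tag{7}
$$

**The recursion.** By inclusion–exclusion, $\Xi_T=\sum_{J\subseteq T}(-1)^{|J|}p_J$. Moreover, $p_J$ factors over the connected components of $J$. Let $J^+$ be $J$ together with its neighbours. For $j\in T$, grouping terms by the component containing $j$ gives
$$
r(T,j):=\frac{\Xi_T}{\Xi_{T-j}}=1+\sum_{\substack{j\in J\subseteq T\\ J\text{ connected}}}(-1)^{|J|}p_J\,\frac{\Xi_{T\setminus J^+}}{\Xi_{T-j}} . \tag{8}
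$$
The last quotient telescopes into a product of at most $d|J|$ factors $1/r(T',j')$ with $T'\subsetneq T$. At most $(ed)^k$ connected sets of size $k$ contain $j$ [BCKL, Lemma 2.1]. Induction on $|T|$, using (7), now shows that $r(T,j)\in[\frac12,\frac32]$.

Define $r_0=1$. Define $r_t$ by (8), keeping only the terms with $|J|\le t$ and using $r_{t-|J|}$ in the telescoping product. By (7), all these values also lie in $[\frac12,\frac32]$.

On that interval, a product of at most $dk$ reciprocals is bounded by $2^{dk}$ and is $dk\,2^{dk+1}$-Lipschitz in the sup norm. Induction on $t$ therefore gives
$$
|r_t-r|\le\sum_{k\le t}(ed\theta)^k\,dk\,2^{dk+1}\,2^{k-t}+\sum_{k>t}(ed\theta)^k2^{dk}\le2^{-t}.
$$

The number $s_t$ of recursive calls satisfies $s_t\le1+\sum_{1\le k\le t}(ed)^kdk\,s_{t-k}$, so $s_t=2^{O(t)}$. The connected sets are listed by growing them one row at a time. The computation is a rational formula of size $2^{O(t)}$, so exact arithmetic costs $2^{O(t)}$ times a polynomial.

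Finally, $\Xi_{[m]}=\prod_jr([j],j)$. Taking $t=\log_2(m/\varepsilon)+O(1)$ completes the proof. ∎

### 4.2 Proof of Theorem 1

By Theorems 2 and 3, there is $\delta=\delta(\Delta)>0$ such that the relevant function $Z_N$ has no zero in the open $\delta$-neighbourhood $\Omega$ of $[0,\Lambda_0+2]$.

Fix a polynomial $\psi$ with rational coefficients and a rational $\sigma\in(0,1)$ such that
$$
\psi(\{|z|\le1\})\subset\Omega,\qquad\psi(0)=\Lambda_0+1,\qquad\psi(\sigma)=0 .
$$
To see that these exist, take the Riemann map $\psi_0$ from the unit disc onto $\Omega$ with $\psi_0(0)=\Lambda_0+1$ and $\psi_0'(0)<0$. By symmetry it has real coefficients and vanishes at some $\sigma_0\in(0,1)$. Choose a rational $\sigma\in(\sigma_0,1)$. Approximate $\psi_0(\sigma_0z/\sigma)$ on the closed disc by a rational polynomial with the same constant term. Then adjust the linear coefficient so that it vanishes at $\sigma$. These choices depend only on $\Delta$.

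On a fixed disc of radius greater than one, the function $f(z)=\log Z_N(\psi(z))$ has an analytic branch that is real for real $z$. Since $[0,1/d]^n\subseteq P\subseteq[0,1]^n$, we have $|f(0)|=O(n)$ and $\Re f\le O(n)$ on that disc. The Borel–Carathéodory inequality then gives $|f|\le C_2n$ on the closed unit disc, with $C_2=C_2(\Delta)$.

Fix a rational $a$ with $0<a<\min(\sigma,1-\sigma)$ and $\psi([0,a])\subseteq[\Lambda_0,\Lambda_0+2]$. Let $f_k$ be the polynomial of degree at most $k$ that interpolates $f$ at $z_j=aj/k$ for $0\le j\le k$. Hermite's remainder formula gives
$$
|f(\sigma)-f_k(\sigma)|
=\left|\frac1{2\pi \mathrm i}\oint_{|z|=1}\frac{f(z)}{z-\sigma}\prod_{j=0}^k\frac{\sigma-z_j}{z-z_j}\,dz\right|
\le\frac{C_2n}{1-\sigma}\Big(\frac{\sigma}{1-a}\Big)^{k+1}.
$$
This is at most $\varepsilon/3$ for some $k=O(\log(2n/\varepsilon))$.

By Lagrange's formula, $f_k(\sigma)$ is an explicit rational linear combination of the values $f(z_j)$. The absolute values of its coefficients sum to at most
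$$
\sum_{j=0}^k\frac{(k/a)^k}{j!\,(k-j)!}=\frac{(2k/a)^k}{k!}\le(2e/a)^k .
$$
It therefore suffices to compute each $f(z_j)$ to additive error $(\varepsilon/3)(2e/a)^{-k}$. This accuracy is inverse polynomial in $n/\varepsilon$, so Lemma 9 achieves it in polynomial time.

We obtain $f(\sigma)=\log Z_N(0)$ to within $2\varepsilon/3$. Exponentiating with logarithmic error at most $\varepsilon/3$, and multiplying by $N^n$ in case (c), gives the required approximation. ∎
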